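\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Op}{\mathcal{O}_p}
\newcommand{\half}{\tfrac12}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Modular branching rules for symplectic and orthogonal groups}
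\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a symplectic or orthogonal group over a field of characteristic $p\neq 2$, with natural module $V$. We determine the socle of $L(\la)\otimes V$ for every irreducible highest weight module $L(\la)$, with no condition relating $p$, $\la$ and the rank of $G$. The answer is an explicit combinatorial rule in the residues of $\la$. We also decide when $L(\la)\otimes V$ is semisimple, and we find the socle of the first level of $L(\la)$ on restriction to the classical subgroup of rank one less. This carries the socle branching rules of Kleshchev and Brundan--Kleshchev from type $A$ to types $B$, $C$ and $D$.
\end{abstract}

\maketitle

\section{Introduction}

In 1995 Kleshchev described the socle of the first level of an irreducible $GL(n)$-module in characteristic $p$, and deduced the modular branching rule for the symmetric groups \cite{Kl}. Brundan and Kleshchev recast this as a description of the socle of $L(\la)\otimes V$, where $V$ is the natural module \cite{BK}. The tensor product splits into translation functors, one for each residue. Each nonzero summand has a simple socle, whose highest weight is read from a reduced signature. Kujawa proved the analogous theorem for the supergroup $GL(m|n)$, working in a modular category $\mathcal O$ \cite{Ku}, and Kleshchev and Shchigolev treated $Q(n)$ \cite{KS}.

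This article solves the same problem for the symplectic and orthogonal groups in every characteristic other than two. To our knowledge no general rule was available for these groups. The translation principle \cite[II.7]{Ja} compares two weights when one lies in the closure of the facet of the other, and tensoring with $V$ often moves between facets that are not so related.

There is also an obstruction to copying the type $A$ answer. The module $V$ is self-dual, so the translation functor $T_i$ of residue $i$ is adjoint to $T_{-i}$. For most $i$ this pair behaves like the Chevalley generators of $\mathfrak{sl}_2$, and the work of Chuang--Rouquier \cite{CR} and Losev \cite{Lo} predicts a signature rule. For $i=0,\pm\half$ it satisfies instead the relations of a coideal subalgebra, as is known from characteristic zero \cite{ES}. At $i=\pm\half$ the socle need not even be simple (Example~\ref{Ex:two}), a phenomenon familiar from Vogan's operators for a double bond \cite{Vo}.

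Our main results are Theorems~\ref{T:rule} and~\ref{T:functors}. They treat all residues at once. The Casimir operator $x$ acts on $T_iL(\la)$ with the single eigenvalue $i$. We compute the nilpotency degree $m$ of $x-i$ by a recursion on the rank, prove that
\[
\soc T_iL(\la)=(x-i)^{m-1}T_iL(\la),
\]
and list the constituents of this socle. There is at most one unless $i=\pm\half$, and there are never more than two.

The plan of the proof comes from \cite{Ku}. We allow all highest weights, not only dominant ones. We encode the central character as a rational function whose zeros and poles count residues. And we detect a map $L(\mu)\to L(\la)\otimes V$ by two conditions on primitive vectors, one for $\la$ and one for $\mu$, inside a one-dimensional Hom-space. In \cite{Kl,Ku,KS} primitive vectors are constructed with elaborate lowering operators. Here we lower by only one level at a time and keep track of the Jordan blocks of $x$. The one deeper level that matters is controlled by the poles of the central character.

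Some ingredients are known. The relations of Section~\ref{S:central} are Nazarov's \cite{Na}, the formula for the central character is that of Perelomov and Popov \cite{PP}, and its expression through the minimal polynomial of $x$ is due to Savage and Webster \cite{SW}. In characteristic zero the minimal polynomial was determined by Protsak \cite{Pr}. We prove all that we need of these results. The case $p=2$ is not treated.

\section{Preliminaries and Main Results}

\subsection{Classical Groups}
Let $\Bbbk$ be an algebraically closed field of characteristic $p\ne2$, possibly $p=0$. For a statement $A$, let $[A]$ be $1$ if $A$ holds and $0$ otherwise.

Let $V$ have dimension $N=2n$ or $2n+1$ and ordered basis
\[
v_1,\dots,v_n,(v_0),v_{-n},\dots,v_{-1},
\]
where $v_0$ occurs only for odd $N$. Fix a form with $(y,z)=\kappa(z,y)$, where $\kappa=\pm1$, such that $(v_j,v_l)=\delta_{j,-l}$ for $j\geq0$ and $(v_j,v_l)=0$ whenever $l\neq -j$. Put $G=G_n=SO(V)$ if $\kappa=1$ and $G=G_n=Sp(V)$ if $\kappa=-1$. We allow $n=0$. Set $\eta=1$ in type $D$ (that is, $\kappa=1$ and $N$ even) and $\eta=-1$ in types $B$ and $C$.

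We use the diagonal torus and the upper triangular Borel subgroup. The vector $v_{\pm j}$ has weight $\pm\ve_j$, and the half sum of the positive roots has coordinates $\rho_j=\half(N-\kappa+1)-j$.

Let $\{v^j\}$ be the basis with $(v^j,v_l)=\delta_{j,l}$. The Lie algebra $\g$ is spanned by the operators
\[
X_{y,z}\colon w\mapsto (z,w)\,y-\kappa(y,w)\,z\qquad(y,z\in V).
\]
The map $y\otimes z\mapsto X_{y,z}$ is $G$-equivariant. So are
\[
b\colon V\otimes V\to\Bbbk,\quad y\otimes z\mapsto (y,z),\qquad c\colon\Bbbk\to V\otimes V,\quad 1\mapsto\sum_l v^l\otimes v_l .
\]

\subsection{Highest Weight Theory}\label{SS:hw}
Let $X_n=\Z^n\cup(\half+\Z)^n$. As in \cite{Ku}, we work in the category $\Op$ of $\Dist(G)$-modules which are direct sums of finite-dimensional weight spaces, with weights in $X_n$ lying below finitely many weights. Half-integral weights make sense because $p\ne2$. The simple objects are the modules $L(\la)$ with highest weight $\la\in X_n$. For dominant $\la$ they are the irreducible rational modules of $G$, or of the spin group. We write $L(\mu)\subseteq M$ to mean that $M$ has a submodule isomorphic to $L(\mu)$.

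Matrix transposition gives an anti-automorphism $\tau$ of $\Dist(G)$, hence a contravariant duality on $\Op$. The modules $L(\la)$, $V$ and $L(\la)\otimes V$ carry nondegenerate symmetric contravariant forms. We use the following standard facts.
\begin{itemize}
\item A highest weight module with a nondegenerate contravariant form is simple.
\item If $f$ is a self-adjoint endomorphism of $L(\la)\otimes V$, then its image has the nondegenerate contravariant form $(fy,fz)\mapsto\langle y,fz\rangle$.
\item By duality and $V\cong V^*$,
\begin{equation}\label{E:symm}
\Hom(L(\mu),L(\la)\otimes V)\cong\Hom(L(\la),L(\mu)\otimes V).
\end{equation}
\end{itemize}

If $\sum_j y_j\otimes v_j\in L(\la)\otimes V$ is primitive, then the last nonzero $y_j$ is primitive. So primitive vectors in $L(\la)\otimes V$ have weights $\la+\nu$, with $\nu$ a weight of $V$. In particular every nonzero submodule contains a simple one, generated by a primitive vector of minimal weight.

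\subsection{Translation Functors}
Let $\Omega=\half\sum_{j,l}X_{v_j,v^l}\otimes X_{v_l,v^j}$. For $M\in\Op$ it acts on $M\otimes V$ by
\begin{equation}\label{E:Omega}
\Omega(y\otimes z)=\sum_l X_{z,v^l}\,y\otimes v_l .
\end{equation}
Put $x=x_M=\Omega+\half(N-\kappa)$. This is an endomorphism of $M\otimes V$, natural in $M$. It is self-adjoint on $L(\la)\otimes V$, because $\tau\otimes\tau$ fixes $\Omega$. For $i\in\Bbbk$ let $T_iM$ be the generalized $i$-eigenspace of $x$. Then $L(\la)\otimes V=\bigoplus_iT_iL(\la)$, and each summand is self-dual.

Define elements of the prime field by
\[
t_j(\la)=\la_j+\rho_j+\half,\qquad s_j(\la)=t_j(\la)-1 .
\]
The Casimir element acts on a highest weight module of weight $\mu$ by $(\mu,\mu+2\rho)$. It follows that $x$ acts on a highest weight subquotient of $L(\la)\otimes V$ of weight $\mu$ by
\begin{equation}\label{E:res}
t_j(\la)\ \text{ if }\mu=\la+\ve_j,\qquad -s_j(\la)\ \text{ if }\mu=\la-\ve_j,\qquad 0\ \text{ if }\mu=\la .
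\end{equation}
Thus $L(\mu)\subseteq T_iL(\la)$ if and only if $L(\la)\subseteq T_{-i}L(\mu)$.

\subsection{Signatures}
For $1\le k\le n+1$ let $\la_{\geq k}=(\la_k,\dots,\la_n)$. This is a weight for $G_{n-k+1}$, with residues $t_k(\la),\dots,t_n(\la)$. We abbreviate $\la_{\ge2}$ to $\la'$. The \emph{$i$-signature} of $\la$ is the sequence
\[
\sigma^i_k(\la)=[t_k(\la)=i]-[s_k(\la)=i]\in\{1,0,-1\}\qquad(1\le k\le n).
\]
For $i\ne0$ put
\begin{equation}\label{E:w}
w_i(\la)=\sum_{k=1}^n\bigl(\sigma^i_k(\la)-\sigma^{-i}_k(\la)\bigr)-[i=\eta/2],
\end{equation}
and let $w_0(\la)\in\{0,1\}$ be the parity of $N+\sum_k\sigma^0_k(\la)$. Define $m_i(\la)$ to be $[i=0\text{ and }N=1]$ if $n=0$, and
\begin{equation}\label{E:m}
m_i(\la)=\max\bigl(0,\ m_i(\la')+\sigma^i_1(\la),\ w_i(\la)\bigr)\qquad\text{if }n\geq1 .
\end{equation}

\begin{definition}\label{D:cogood}
Let $1\le j\le n$ and $i=t_j(\la)$. We say that $j$ is \emph{cogood} for $\la$ if $m_i(\la_{\geq j+1})=0$ and
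\[
1+\sigma^i_k(\la)+\dots+\sigma^i_{j-1}(\la)\ \geq\ \max\bigl(1,\,w_i(\la_{\geq k})\bigr)\qquad\text{for all }1\le k\le j .
\]
\end{definition}

\subsection{Main Results}

\begin{theorem}\label{T:rule}
Let $\la,\mu\in X_n$. The space $\Hom(L(\mu),L(\la)\otimes V)$ has dimension at most one. It is nonzero exactly in the following cases.
\begin{enumerate}
\item[(i)] $\mu=\la+\ve_j$ and $j$ is cogood for $\la$.
\item[(ii)] $\mu=\la-\ve_j$ and $j$ is cogood for $\mu$.
\item[(iii)] $\mu=\la$, $N$ is odd, and $\sigma^0_k(\la)+\dots+\sigma^0_n(\la)\geq0$ for all $1\le k\le n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:functors}
Let $\la\in X_n$, $i\in\Bbbk$ and $m=m_i(\la)$. Then $T_iL(\la)\ne0$ if and only if $m\geq1$. In that case:
\begin{enumerate}
\item[(i)] $x-i$ has nilpotency degree $m$ on $T_iL(\la)$, and
\[
\soc T_iL(\la)=(x-i)^{m-1}T_iL(\la).
\]
\item[(ii)] $T_iL(\la)$ is semisimple if and only if $m=1$.
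\item[(iii)] If $i\neq\pm\half$, then $T_iL(\la)$ is indecomposable with simple socle and cosocle. If $i=\pm\half$, then its socle has at most two simple summands.
\end{enumerate}
\end{theorem}

In Section~\ref{S:translation} we deduce a semisimplicity criterion for $L(\la)\otimes V$ and the branching rule from $G_n$ to $G_{n-1}$.

\section{Central Characters}\label{S:central}

Let $q_\la(u)$ be the minimal polynomial of $x$ on $L(\la)\otimes V$. It exists because this module is generated by finitely many weight spaces. \emph{From now on $m_i(\la)$ denotes the multiplicity of $i$ as a root of $q_\la$.} Proposition~\ref{P:minpoly} will show that this agrees with \eqref{E:m}.

\subsection{Some Relations}
On $M\otimes V\otimes V$ consider the commuting operators $x_1=x_M\otimes1$ and $x_2=x_{M\otimes V}$. Let $\xi$ be the flip of the last two factors and let $E=1\otimes cb$. We write $b$ and $c$ also for $1\otimes b$ and $1\otimes c$.

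By \eqref{E:Omega}, $\Omega$ acts on $V\otimes V$ as $\xi-E$. Hence $x_2=\xi x_1\xi+\xi-E$. Since $c$ is invariant, $bc=N$, $\xi c=\kappa c$ and $b\xi=\kappa b$, we obtain
\begin{equation}\label{E:rel}
\xi x_1-x_2\xi=\kappa E-1,\qquad x_2c=-x_1c .
\end{equation}

For $f\in\End(L(\la)\otimes V)$, the partial trace $\tr f=b(f\otimes1)c$ lies in $\End L(\la)=\Bbbk$. Suppose $f=\iota\pi$ with $\pi\colon L(\la)\otimes V\to K$ and $\iota\colon K\to L(\la)\otimes V$. Then $\tr f$ is the composite
\begin{equation}\label{E:trace}
L(\la)\xrightarrow{(\pi\otimes1)c}K\otimes V\xrightarrow{b(\iota\otimes1)}L(\la).
\end{equation}
By adjunction, both arrows are nonzero when $\pi$ and $\iota$ are.

\subsection{The Generating Function}
Put
\[
R_\la(u)=\tr\bigl((u-x)^{-1}\bigr),\qquad O_\la(u)=1+R_\la(u)-\frac{\kappa}{2u}.
\]
These are rational functions, and $q_\la(u)R_\la(u)$ is a polynomial.

\begin{lemma}\label{L:O}
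Write $s_k=s_k(\la)$ and $t_k=t_k(\la)$. Then
\begin{align}
O_\la(u)&=\Bigl((-1)^{\deg q_\la}-\frac{\kappa}{2u}\Bigr)\frac{q_\la(-u)}{q_\la(u)},\label{E:O1}\\
O_\la(u)&=\Bigl(1-\frac{\eta}{2u}\Bigr)\prod_{k=1}^n\frac{(u-s_k)(u+t_k)}{(u-t_k)(u+s_k)}.\label{E:O2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{E:rel},
\[
\xi x_1^r-x_2^r\xi=\sum_{a+a'=r-1}x_2^{a}(\kappa E-1)x_1^{a'}.
\]
Compose with $c$. For every polynomial $f$ this gives $\xi f(x_1)c=\hat f(x_1)c$, where
\[
\hat f(u)=\kappa f(-u)+\kappa\tr\frac{f(x)-f(-u)}{x+u}-\frac{f(u)-f(-u)}{2u}.
\]
Take $f=q=q_\la$. Then $\hat q(x_1)c=0$, so $\hat q(x)=0$ and $q$ divides $\hat q$. Comparing leading terms gives $\hat q=\kappa(-1)^{\deg q}q$. On the other hand, $q(x)=0$ gives
\[
\hat q(u)=\kappa\,q(-u)\,O_\la(-u)-\frac{q(u)}{2u}.
\]
Together these yield \eqref{E:O1}.

Each $\tr(x^r)$ is the action of a weight zero element of the enveloping algebra defined over $\Z[\half]$. So it is a polynomial in $\la$ with coefficients in $\Z[\half]$, independent of $p$. It therefore suffices to prove \eqref{E:O2} over $\C$ for a Zariski dense set of dominant $\la$. For $\la$ far from the walls, $L(\la)\otimes V$ is the direct sum of the $L(\la+\nu)$ over all weights $\nu$ of $V$, and the eigenvalues \eqref{E:res} are distinct. Thus $q_\la(u)=u^{N-2n}\prod_k(u-t_k)(u+s_k)$, and \eqref{E:O1} becomes \eqref{E:O2}.
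\end{proof}

For $i\ne0$ define $\delta_i(\la)=m_i(\la)-m_{-i}(\la)-w_i(\la)$.

\begin{corollary}\label{C:w}
Let $\la\in X_n$ and $i\in\Bbbk$.
\begin{enumerate}
\item[(i)] $R_\la$ has a pole of order $\max(0,w_i(\la))$ at $i$. In particular $w_i(\la)\le m_i(\la)$.
\item[(ii)] If $i\neq0$, then $\delta_i(\la)\in\{0,1\}$ and $\delta_i(\la)+\delta_{-i}(\la)=[i=\pm\half]$.
\item[(iii)] If $i=t_j(\la)\ne0$, then $w_i(\la)+w_{-i}(\la+\ve_j)=2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $i\ne0$, \eqref{E:O2} shows that $O_\la$ vanishes to order $-w_i(\la)$ at $i$. This gives (i) for such $i$, and comparison with \eqref{E:O1} gives (ii).

At $u=0$ the $k$th factor of \eqref{E:O2} takes the value $-1$ if $\sigma^0_k\ne0$, and $1$ otherwise. So $R_\la$ has at most a simple pole at $0$, with residue $\half(\kappa-\eta(-1)^{\sum_k\sigma^0_k})$. As $\eta=\kappa(-1)^N$, this residue is nonzero exactly when $w_0(\la)=1$.

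For (iii), \eqref{E:O2} gives
\[
\frac{O_{\la+\ve_j}(u)}{O_\la(u)}=\frac{(u-i)^2\,\bigl((u+i)^2-1\bigr)}{(u+i)^2\,\bigl((u-i)^2-1\bigr)}.
\]
Hence $w_{-i}(\la+\ve_j)=w_{-i}(\la)+2+[i=\pm\half]$. Finally $w_i(\la)+w_{-i}(\la)=-[i=\pm\half]$ by \eqref{E:w}.
\end{proof}

The relations \eqref{E:rel} also show that a simple submodule lies at the bottom of a long Jordan block.

\begin{lemma}\label{L:crossing}
If $i\ne0$ and $L(\mu)\subseteq T_iL(\la)$, then
\[
L(\mu)\subseteq(x-i)^{m_i(\mu)}\,T_iL(\la).
\]
\end{lemma}

\begin{proof}
Put $K=L(\mu)$, $L=L(\la)$ and $m=m_i(\mu)$. We may assume $m\geq1$. By \eqref{E:symm} and duality there is a surjection $\pi\colon K\otimes V\to L$ with $\pi x_K=-i\pi$. Since $i\neq-i$, it kills $T_iK$. The map $\iota=(\pi\otimes1)c\colon K\to L\otimes V$ is nonzero, and $(x_L-i)\iota=0$ by \eqref{E:rel}.

Let $\theta$ be the restriction of $(\pi\otimes1)\xi$ to $T_iK\otimes V$. On this module \eqref{E:rel} gives $\theta x_1-x_L\theta=\kappa\,\iota b$. Iterating, and using $(x_L-i)\iota=0$, we get
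\[
\theta(x_1-i)^m-(x_L-i)^m\theta=\kappa\,\iota b\,(x_1-i)^{m-1}.
\]
The first term vanishes. The submodule $S=(x_K-i)^{m-1}T_iK$ is nonzero, so $b\colon S\otimes V\to K$ is nonzero by adjunction, hence onto. Thus $(x_L-i)^m\theta$ has image $\iota(K)$. As $\iota(K)\subseteq T_iL$, the lemma follows.
\end{proof}

\section{Lowering Operators}\label{S:lowering}

In this section $n\geq1$. Fix $\la$ and write
\[
L=L(\la),\qquad M=L\otimes V,\qquad s=s_1(\la),\qquad t=t_1(\la)=s+1 .
\]
Let $P$ be the stabilizer of $\Bbbk v_1$ and $U$ its unipotent radical. Its Levi subgroup is $GL(1)\times G_{n-1}$, where $G_{n-1}$ acts on the span $V'$ of the $v_j$ with $j\ne\pm1$.

The \emph{levels} $L_d$ and $M_d$, for $d\geq0$, are the sums of the weight spaces with first coordinate $\la_1-d$ and $\la_1+1-d$ respectively. Subquotients of $M$ inherit this numbering. The top level $L_0$ is the simple $\Dist(G_{n-1})$-module $L(\la')$. Put $Y=L_0\otimes V'$, and let $\Omega'$ and $x'$ be the operators for $G_{n-1}$. Then
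\[
M_0=L_0\otimes v_1,\qquad M_1=(L_1\otimes v_1)\oplus Y .
\]

\subsection{The First Level}
For $z\in V'$ define the raising operator $e_z=X_{v_1,z}$ and the lowering operator $f_z=X_{z,v^1}$. They span the parts of $\Dist(U)$, and of its opposite, which change the level by one. Define $\Dist(G_{n-1})$-homomorphisms
\[
\phi\colon Y\to L_1,\quad y\otimes z\mapsto f_zy,\qquad\psi\colon L_1\to Y,\quad w\mapsto\sum_{l\ne\pm1}e_{v^l}w\otimes v_l .
\]

\begin{lemma}\label{L:level}
We have $\psi\phi=s-x'$, and $\psi$ is an isomorphism from $L_1$ onto $Y^s:=(x'-s)Y$.
\end{lemma}

\begin{proof}
The map $\phi$ is onto because $L_0$ generates $L$. The map $\psi$ is injective because a vector of $L_1$ killed by all $e_z$ generates a proper submodule.

For $y,z\in V'$ we have $f_zv_1=z$ and $f_zy=-(y,z)v^1$. Equivariance of $X$ then gives
\[
[e_y,f_z]=(y,z)X_{v_1,v^1}-X_{z,y}.
\]
Since $X_{v_1,v^1}$ acts on $L_0$ by $\la_1$, we get $\psi\phi=\la_1-\Omega'$. This equals $s-x'$, because $s=\la_1+\half(N-2-\kappa)$.
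\end{proof}

Using $\psi$, we identify $M_1$ with $Y^s\oplus Y$. Let $\Pi\subseteq M_1$ be the space of vectors killed by all $e_z$, and let $M^+$ be the submodule of $M$ generated by $M_0$. The latter is a highest weight module of weight $\la+\ve_1$, on which $x$ acts by $t$.

\begin{lemma}\label{L:M1}
With this notation:
\begin{enumerate}
\item[(i)] $\Pi=\{(-y,y):y\in Y^s\}\cong Y^s$, and $x$ acts on $\Pi$ as $x'$.
\item[(ii)] $(x-t)M_1=\Pi$.
\item[(iii)] $M^+\cap M_1=\{((s-x')y,\,y):y\in Y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $e_yz=(y,z)v_1$ for $y,z\in V'$. So $(w,y)$ is killed by all $e_z$ if and only if $w+y=0$. By \eqref{E:Omega}, for $y\in Y$ and $w\in L_1$,
\[
xy=\phi(y)\otimes v_1+(x'+1)y,\qquad x(w\otimes v_1)=s\,w\otimes v_1+\psi(w).
\]
In the coordinates $Y^s\oplus Y$ this reads
\[
(x-t)(w,y)=(-y',y'),\qquad\text{where }y'=w-(s-x')y .
\]
Parts (i) and (ii) follow. Part (iii) follows from $f_z(y\otimes v_1)=f_zy\otimes v_1+y\otimes z$.
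\end{proof}

\subsection{Filtrations and Hom-spaces}

\begin{lemma}\label{L:quotient}
Let $Q$ be a nonzero quotient of $M$ whose levels $0$ and $1$ vanish. Then $Q$ is a highest weight module of weight $\la-\ve_1$. If $Q$ has a nondegenerate contravariant form, then $Q\cong L(\la-\ve_1)$.
\end{lemma}

\begin{proof}
The module $M$ is generated by $L_0\otimes V$. So $Q$ is generated by the image of $L_0\otimes v_{-1}$, hence by the image of $v_\la\otimes v_{-1}$, where $v_\la$ is a highest weight vector of $L$. This image is primitive.
\end{proof}

The next lemma adapts the argument by which \cite{Ku} recognizes good indices as those that are both normal and conormal.

\begin{lemma}\label{L:hom}
For all $\mu\in X_n$ we have $\dim\Hom(L(\mu),M)\le1$. If $\mu_1=\la_1$, then $L(\mu)\subseteq M$ if and only if
\[
L(\mu')\subseteq(x'-s)\bigl(L(\la')\otimes V'\bigr)\quad\text{and}\quad L(\la')\subseteq(x'-s)\bigl(L(\mu')\otimes V'\bigr).
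\]
In that case the copy of $L(\mu')$ in $\Pi$ generates the copy of $L(\mu)$ in $M$.
\end{lemma}

\begin{proof}
Let $\Delta(\mu)=\Dist(G)\otimes_{\Dist(P)}L(\mu)_0$, and let $\nabla(\mu)$ be its contravariant dual. These modules have simple cosocle and simple socle $L(\mu)$ respectively. By the tensor identity and Frobenius reciprocity,
\[
H:=\Hom(\Delta(\mu),\nabla(\la)\otimes V)\cong\Hom\bigl(L(\mu)_0\otimes V,\ L(\la)_0\bigr),
\]
where the second space is taken over the Levi subgroup. By induction on $n$, it has dimension at most one. The corresponding bound in rank zero is trivial.

Inside $H$, the space $\Hom(L(\mu),M)$ is the intersection of the subspaces $\Hom(\Delta(\mu),M)$ and $\Hom(L(\mu),\nabla(\la)\otimes V)$. So it is nonzero exactly when both of them are, and then all three equal $H$. By duality, the second subspace is isomorphic to $\Hom(\Delta(\la),L(\mu)\otimes V)$.

If $\mu_1=\la_1$, then $\Hom(\Delta(\mu),M)\cong\Hom(L(\mu'),\Pi)$. Now apply Lemma~\ref{L:M1}(i) to both $\la$ and $\mu$.
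\end{proof}

\subsection{The Minimal Polynomial}
Put
\[
r_i(\la)=\max\bigl(0,\ m_i(\la')+\sigma^i_1(\la)\bigr).
\]

\begin{proposition}\label{P:minpoly}
We have $m_i(\la)=\max(r_i(\la),w_i(\la))$. If $m_i(\la)>r_i(\la)$, then $i=-s$, $m_i(\la)=r_i(\la)+1$, and
\[
(x-i)^{r_i(\la)}\,T_iL\cong L(\la-\ve_1).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{L:M1}, the minimal polynomial of $x$ on $M_0\oplus M_1$ is
\[
g(u)=(u-t)\,\frac{q_{\la'}(u)}{\gcd(q_{\la'}(u),\,u-s)}.
\]
It has $i$ as a root of multiplicity $r_i(\la)$, and it divides $q_\la$. If $g(x)=0$, then $q_\la=g$, and Corollary~\ref{C:w}(i) finishes the proof.

Suppose $g(x)\neq0$. Since $g(x)$ is self-adjoint, Lemma~\ref{L:quotient} shows that its image is $K=L(\la-\ve_1)$. On this image $x$ acts by $-s$, so $q_\la(u)=g(u)(u+s)$. It remains to show that $w_{-s}(\la)=m_{-s}(\la)$.

Write $\tr g(x)$ as the composite \eqref{E:trace}. The highest weight of $K\otimes V$ is $\la$, and it has multiplicity one. Both arrows in \eqref{E:trace} are therefore bijective on the $\la$-weight spaces, and $\tr g(x)\ne0$. Modulo polynomials,
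\[
g(u)R_\la(u)\equiv\tr\frac{g(x)}{u-x}=\frac{\tr g(x)}{u+s}.
\]
So $R_\la$ has a pole of order $r_{-s}(\la)+1$ at $-s$. Now use Corollary~\ref{C:w}(i).
\end{proof}

In rank zero, $V=0$ unless $N=1$, and then $x=0$. Hence the multiplicities $m_i(\la)$ are the numbers defined by \eqref{E:m}.

\section{Translation Functors}\label{S:translation}

We keep the notation of Section~\ref{S:lowering}. A simple submodule $L(\mu)$ of $M$ is of one of three kinds. We call it \emph{upper} if $\mu=\la+\ve_1$, \emph{inherited} if $\mu_1=\la_1$, and \emph{lower} if $\mu=\la-\ve_1$. By \eqref{E:symm}, $L(\mu)$ is a lower submodule of $L(\la)\otimes V$ exactly when $L(\la)$ is an upper submodule of $L(\mu)\otimes V$.

\subsection{The First Coordinate}

\begin{proposition}\label{P:upper}
We have $L(\la+\ve_1)\subseteq M$ if and only if $m_t(\la')=0$ and $m_t(\la)=1$.
\end{proposition}

\begin{proof}
The containment holds if and only if $M^+$ is simple. If $m_t(\la')\geq1$, choose $0\ne y\in Y$ with $x'y=ty$. By Lemma~\ref{L:M1}, the vector $((s-x')y,y)=(-y,y)$ lies in $M^+\cap\Pi$. So $M^+$ is not simple.

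Assume from now on that $m_t(\la')=0$. Then $r_t(\la)=1$, and $x'-t$ is invertible on $Y$. By Lemma~\ref{L:M1} we have $M_1=(M^+\cap M_1)\oplus\Pi$ and $\Pi\cap T_tL=0$. Thus levels $0$ and $1$ of $T_tL/M^+$ vanish. Lemma~\ref{L:quotient} and \eqref{E:res} give
\begin{equation}\label{E:star}
(x-t)T_tL\subseteq M^+,\qquad\text{and}\qquad T_tL=M^+\ \text{ unless }t=-s .
\end{equation}
If $m_t(\la)>1$, then $L(\la-\ve_1)\cong(x-t)T_tL\subseteq M^+$ by Proposition~\ref{P:minpoly}. So $M^+$ is not simple.

Finally let $m_t(\la)=1$, and suppose that $M^+$ is not simple. It then contains a proper simple submodule $K$. Since $\Pi\cap T_tL=0$, this submodule is lower. So $K\cong L(\mu)$ with $\mu=\la-\ve_1$, and $t=-s$, which means $t=\half$.

Now $L$ is an upper submodule of $K\otimes V$, of residue $t_1(\mu)=-\half$. The first paragraph, applied to $\mu$, gives $m_{-1/2}(\la')=0$. Since $-s_1(\mu)=\frac32\ne-\half$, statement \eqref{E:star} for $\mu$ gives $T_{-1/2}K\cong L$. By Corollary~\ref{C:w},
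\[
w_{-1/2}(\mu)=2-w_{1/2}(\la)\geq2-m_{1/2}(\la)=1 .
\]
So $R_\mu$ has a simple pole at $-\half$. Its residue there is the partial trace of the projection of $K\otimes V$ onto $T_{-1/2}K$, which is therefore nonzero. By \eqref{E:trace}, some composite $K\to M\to K$ is nonzero.

By Lemma~\ref{L:hom}, $K$ is the only submodule of $M$ isomorphic to $L(\mu)$. Hence $K$ is a direct summand of $M$, and so of $M^+$. This is impossible, since a highest weight module is indecomposable.
\end{proof}

\begin{corollary}\label{C:lower}
Suppose $\mu=\la-\ve_1$ and $L(\mu)\subseteq T_iL$. Then $i=-s$, $m_{-i}(\la')=0$, $m_{-i}(\mu)=1$ and $m_i(\la)=w_i(\la)$. If $i=0$, then $m_0(\la)=1$. If $i\neq0$, then
\[
m_i(\la)=r_i(\la)+1-\delta_i(\la').
\]
\end{corollary}

\begin{proof}
The first three statements follow from \eqref{E:res} and Proposition~\ref{P:upper} for $\mu$. If $i=0$, then $r_0(\la)=0$ and $m_0(\la)\ge1$, so $m_0(\la)=w_0(\la)=1$.

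Let $i\ne0$. Then $\sigma^i_1(\la)\geq0$ and $\sigma^{-i}_1(\la)=-1$. Also $w_i(\la')=m_i(\la')-\delta_i(\la')$, because $m_{-i}(\la')=0$. Therefore
\[
w_i(\la)=w_i(\la')+\sigma^i_1(\la)+1=r_i(\la)+1-\delta_i(\la')\geq r_i(\la),
\]
and Proposition~\ref{P:minpoly} applies.
\end{proof}

\subsection{Translation Functors and Irreducible Modules}

\begin{theorem}\label{T:induction}
Let $n\geq0$, $\la\in X_n$ and $i\in\Bbbk$. Put $m=m_i(\la)$.
\begin{enumerate}
\item[(a)] Suppose $n\geq1$, $\mu_1=\la_1$ and $L(\mu')\subseteq T_iL(\la')$. Then $L(\mu)\subseteq T_iL(\la)$ if and only if $m=m_i(\la')+\sigma^i_1(\la)\geq1$.
\item[(b)] Suppose $L(\mu)\subseteq T_iL(\la)$. Then $m_{-i}(\mu)=m-w_i(\la)+1$ if $i\ne0$, and $m_0(\mu)=m$ if $i=0$.
\item[(c)] If $m\geq1$, then $\soc T_iL(\la)=(x-i)^{m-1}T_iL(\la)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $n\geq1$ and write
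\[
m'=m_i(\la'),\qquad r=r_i(\la),\qquad\alpha=\sigma^i_1(\la),\qquad\beta=\sigma^{-i}_1(\la).
\]
For $i\ne0$ we have $w_i(\la)=w_i(\la')+\alpha-\beta$.

\smallskip
(a) Here $m'\geq1$. By (c) for $\la'$, the first condition of Lemma~\ref{L:hom} fails exactly when $s=i$ and $m'=1$. So it is equivalent to $m'+\alpha\geq1$. In the same way, the second condition is equivalent to $m_{-i}(\mu')+\beta\geq1$.

If $i\neq0$, then (b) for $\la'$ turns the second inequality into $m'+\alpha\geq w_i(\la)$. If $i=0$, then it coincides with the first, which implies $m'+\alpha\geq w_0(\la)$. In both cases the two conditions together say that $m'+\alpha\geq\max(1,w_i(\la))$. By \eqref{E:m} this is the assertion.

\smallskip
(b) If $L(\mu)$ is inherited, then (a) for $\la$ and for $\mu$ gives $m=m'+\alpha$ and $m_{-i}(\mu)=m_{-i}(\mu')+\beta$. The claim follows from (b) for $\la'$.

If $L(\mu)$ is lower, the claim is contained in Corollary~\ref{C:lower}.

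If $L(\mu)$ is upper, then $m=1$, and Corollary~\ref{C:lower} applies to $\mu$. For $i=0$ it gives $m_0(\mu)=1$. For $i\ne0$ it gives $m_{-i}(\mu)=w_{-i}(\mu)$, which equals $2-w_i(\la)$ by Corollary~\ref{C:w}(iii).

\smallskip
(c) Let $S=(x-i)^{m-1}T_iL$. Suppose first that $m>r$. By Proposition~\ref{P:upper} and (a), $T_iL$ has no upper or inherited simple submodule. By Proposition~\ref{P:minpoly}, $S\cong L(\la-\ve_1)$. So $S$ is the socle.

Now suppose $m=r\geq1$. Let $S^\circ$ be the submodule generated by levels $0$ and $1$ of $S$.

\smallskip
\noindent{\bf Claim 1.} \emph{$S^\circ$ is the sum of the upper and inherited simple submodules of $T_iL$.}
\smallskip

If $m'=0$, then $i=t$ and $m=1$, so $S=T_tL$. There is no inherited submodule. By Proposition~\ref{P:upper} and its proof, $S^\circ=M^+$ is simple.

If $m'\geq1$, there is no upper submodule, and $m=m'+\alpha$. When $i=t$ we have $m\geq2$, so in all cases level $0$ of $S$ vanishes. By Lemma~\ref{L:M1}(i),(ii), level $1$ of $S$ lies in $\Pi\cong Y^s$ and corresponds to $(x'-i)^{m'-1}T_iL(\la')$. This can be checked separately for $i=t$, for $i=s$, and for all other $i$, where $m$ is $m'+1$, $m'-1$ and $m'$ respectively. By induction this module is $\soc T_iL(\la')$. By (a) and Lemma~\ref{L:hom}, each of its simple summands generates an inherited simple submodule of $T_iL$, and all inherited ones arise in this way.

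\smallskip
\noindent{\bf Claim 2.} \emph{$S$ is semisimple.}
\smallskip

The module $S$ is the image of a polynomial in $x$, so it has a nondegenerate contravariant form. Distinct levels are orthogonal, and $S^\circ$ contains levels $0$ and $1$ of $S$. So the radical of the form on $S^\circ$ is a submodule whose levels $0$ and $1$ vanish. By Claim 1 it is zero. Thus $S=S^\circ\oplus S^\flat$, where $S^\flat$ is the orthogonal complement. This complement is a quotient of $M$, so by Lemma~\ref{L:quotient} it is zero or simple.

\smallskip
\noindent{\bf Claim 3.} \emph{A lower simple submodule $L(\mu)$ of $T_iL$ lies in $S$.}
\smallskip

This is clear if $m=1$, so by Corollary~\ref{C:lower} we may assume $i\neq0$. We have $s_1(\mu)=s-1$ and $\mu'=\la'$, so
\[
m_i(\mu)\geq m'-[s-1=i],\qquad\text{while}\qquad m=r\le m'+[s+1=i].
\]
Since $p\ne2$, the two brackets are not both $1$. Hence $m_i(\mu)\geq m-1$, and Lemma~\ref{L:crossing} gives $L(\mu)\subseteq S$.

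\smallskip
Claims 1 and 3 show that $\soc T_iL\subseteq S$, and Claim 2 gives the reverse inclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rule}]
The bound on the dimension is in Lemma~\ref{L:hom}. By Subsection~\ref{SS:hw}, only $\mu=\la\pm\ve_j$ and, for odd $N$, $\mu=\la$ can occur.

Let $\mu=\la+\ve_j$ and $i=t_j(\la)$. By Proposition~\ref{P:upper}, $L(\mu_{\geq j})\subseteq T_iL(\la_{\geq j})$ if and only if $m_i(\la_{\geq j+1})=0$ and $m_i(\la_{\geq j})=1$. By Lemma~\ref{L:hom} and Theorem~\ref{T:induction}(a), this containment persists as the coordinates $k=j-1,\dots,1$ are restored if and only if
\[
m_i(\la_{\geq k})=m_i(\la_{\geq k+1})+\sigma^i_k(\la)\geq1\qquad\text{for all }k<j .
\]
By \eqref{E:m}, these conditions together say that $j$ is cogood for $\la$. This proves (i), and (ii) follows by \eqref{E:symm}.

For (iii), argue in the same way, starting from rank zero, where $V$ is trivial and $m_0=1$. The inequalities involving $w_0$ are automatic, since $w_0\le1$.
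\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:functors}]
The first statement and (i) are Proposition~\ref{P:minpoly} and Theorem~\ref{T:induction}(c). Part (ii) follows from (i), since $(x-i)^{m-1}$ is not surjective when $m\geq2$. For (iii), it suffices by self-duality to prove the following by induction on $n$:
\begin{equation}\label{E:two}
\parbox{0.8\textwidth}{if $\soc T_iL(\la)$ is nonzero and not simple, then it has two simple summands, $i=\pm\half$, and $\delta_i(\la)=0$.}
\end{equation}
Upper and inherited submodules never occur together, by Proposition~\ref{P:upper}. There are two cases.

Suppose there is a lower submodule. If there is also an upper one, then $i=t=-s$, so $i=\half$, and there are just two. Otherwise there is an inherited one, so $m_i(\la')\geq1$ and $m_i(\la)=r_i(\la)$. Corollary~\ref{C:lower} then gives $i\neq0$ and $\delta_i(\la')=1$. So $i=\pm\half$, and $\soc T_iL(\la')$ is simple by induction. Again there are just two. In both situations $m_i(\la)=w_i(\la)$, so $\delta_i(\la)=-m_{-i}(\la)\le0$, and $\delta_i(\la)=0$.

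Suppose instead that all simple submodules are inherited. By induction there are two of them, $i=\pm\half$, and $\delta_i(\la')=0$. With $\beta=\sigma^{-i}_1(\la)$, Theorem~\ref{T:induction}(a) gives
\[
m_i(\la)-w_i(\la)=m_i(\la')-w_i(\la')+\beta=m_{-i}(\la')+\beta\le m_{-i}(\la).
\]
So $\delta_i(\la)=0$ in this case too.
\end{proof}

\begin{corollary}
The module $L(\la)\otimes V$ is semisimple if and only if $m_i(\la)\le1$ for all $i$. Its socle is always multiplicity free, and if $p>0$ it has at most $p+1$ simple summands.
\end{corollary}

\begin{proof}
Only the last statement needs comment. All residues lie in $\mathbb F_p$. By \eqref{E:two} and Corollary~\ref{C:w}(ii), at most one of them contributes two summands.
\end{proof}

\begin{corollary}[Branching rule]
Let $n\geq1$ and $s=s_1(\la)$. The first level $L(\la)_1$ has a multiplicity free socle over $G_{n-1}$. This socle consists of the simple submodules of those $T_iL(\la')$ for which $i\ne s$ or $m_s(\la')\geq2$; they are listed by Theorem~\ref{T:rule}. The first level is semisimple if and only if $m_i(\la')\le1+[i=s]$ for all $i$.
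\end{corollary}

\begin{proof}
By Lemma~\ref{L:level},
\[
L(\la)_1\cong(x'-s)T_sL(\la')\oplus\bigoplus_{i\ne s}T_iL(\la').
\]
Apply Theorem~\ref{T:functors}(i) to $\la'$.
\end{proof}

\section{Ordinary and Special Residues}

We finish by comparing Definition~\ref{D:cogood} with the rule in type $A$. Write signatures with the symbols $+$, $0$, $-$. Reduce them by repeatedly cancelling a $-$ against a later $+$ when only zeros lie between them.

\begin{remark}
Let $i\notin\{0,\pm\half\}$, and consider the doubled signature
\[
(\sigma^i_1,\dots,\sigma^i_n,\,-\sigma^{-i}_n,\dots,-\sigma^{-i}_1).
\]
Its sum is $w_i(\la)$. Induction with \eqref{E:m} shows that $m_i(\la)$ is the number of $+$'s in its reduction. An index $j$ with $t_j(\la)=i$ is cogood exactly when it is the position of the rightmost of these. So at ordinary residues we recover the crystal rule of \cite{BK,Ku}, applied to a word of length $2n$.
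\end{remark}

\begin{remark}
Let $i=0$, and suppose that $(\sigma^0_1,\dots,\sigma^0_n)$ reduces to $a$ pluses followed by $a'$ minuses. Induction with \eqref{E:m} gives
\[
m_0(\la)=a+[\,a'+N\text{ is odd}\,].
\]
The functor $T_0$ is self-adjoint. By Theorems~\ref{T:functors}(iii) and~\ref{T:induction}(b), taking the socle of $T_0L(\la)$ defines an involution on the weights with $m_0(\la)\geq1$, and this involution preserves $m_0$.
\end{remark}

At $i=\pm\half$ the bound in Theorem~\ref{T:functors}(iii) is attained, even for dominant weights.

\begin{example}\label{Ex:two}
Let $G=Sp_4$, $p=5$ and $\la=(3,0)$. Then $(t_1,t_2)=(\half,\frac32)$. We find $m_{\pm1/2}(\la')=0$ and $w_{1/2}(\la)=1$, so $1$ is cogood for $\la$ and $m_{1/2}(\la)=1$. For $\mu=(2,0)$ we have $t_1(\mu)=-\half$ and $w_{-1/2}(\mu)=1$, so $1$ is cogood for $\mu$ as well. Therefore
\[
T_{1/2}L(3,0)\cong L(4,0)\oplus L(2,0).
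\]
The two summands are the fourth and second symmetric powers of $V$. Their highest weights are linked, so the decomposition into blocks does not separate them.
\end{example}

\end{document}
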